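# Poisson statistics for Anderson–Bernoulli operators on strips and on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Han proved that the unfolded eigenvalues of the Anderson model on $\mathbb Z$ with a bounded nonconstant iid potential are locally Poisson in the interior of the spectrum. We extend this to strips of every width, to every nondegenerate potential law, and to every energy of the spectrum, including the edges. We then treat $\mathbb Z^d$. In the localized regime, with no regularity assumption on the law, we prove simplicity of the spectrum, Poisson statistics at all but a vanishing fraction of energies, and the exponential level-spacing law. This covers the Anderson–Bernoulli model near the bottom of the spectrum in every dimension.

## 1. Introduction

The variables $v_x$ are iid with a law $\mu$ that is not a point mass. We consider two models.

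* **Strip.** Let $A$ be a real symmetric $W\times W$ matrix whose graph $\{a\ne b:A_{ab}\neq0\}$ is connected. For $u_j\in\mathbb R^W$, put
$$(Hu)_j=u_{j-1}+u_{j+1}+(A+V_j)u_j,\qquad V_j=\operatorname{diag}(v_{j,1},\dots,v_{j,W}).$$
Let $\Lambda_n=[1,n]\times[1,W]$.
* **Lattice.** On $\mathbb Z^d$, put $(Hu)(x)=\sum_{y\sim x}u(y)+v_xu(x)$. Let $|x|$ be the sup norm, $Q_r=\{|x|\le r\}$, and $\Lambda_n=Q_n$.

Let $H_\Lambda$ be the restriction of $H$ to $\Lambda$, and let $\mathcal N_\Lambda(I)$ count its eigenvalues in $I$ with multiplicity. The integrated density of states
$$N(E)=\lim_n|\Lambda_n|^{-1}\mathcal N_{\Lambda_n}((-\infty,E])$$
exists almost surely and is a deterministic continuous distribution function. On the strip this needs no moment assumption, because deleting a column changes the counting function by at most $W$ and multiplicities are at most $W$. Write $\nu=dN$, $\Sigma=\operatorname{supp}\nu$, and
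$$\xi_{n,E}=\sum_{\lambda\in\operatorname{spec}H_{\Lambda_n}}\delta_{|\Lambda_n|(N(\lambda)-N(E))}.$$
Let $\Pi$ be the Poisson process of unit intensity.

### Previous results

For laws with a bounded density, Poisson statistics in the localized regime are due to Minami [Mi], following Molchanov [Mo]. Germinet and Klopp obtained unfolded statistics and level spacings [GK1], and edge statistics in one dimension [GK2]. Simplicity of the eigenvalues is proved in [Si, KM]. All these results use regularity of $\mu$.

For atomic laws on $\mathbb Z$, Bourgain [Bo] treated certain small algebraic Bernoulli couplings, and Hislop and Nakano gave a result conditional on regularity of $N$ (see [Han, §1.3]). The best result is Han's [Han]: *if $W=1$, $\mu$ has compact support and $E\in\operatorname{int}\Sigma$, then $\xi_{n,E}\Rightarrow\Pi$.*

On $\mathbb Z^d$, Bernoulli localization near the bottom of the spectrum was proved by Ding and Smart for $d=2$ [DS], Li and Zhang for $d=3$ [LZ], and Li, Liu and Zhang for $d\ge4$ [LLZ]. Imbrie [Im] proved localization and eigenvalue separation bounds at large disorder for discrete laws with many values. To my knowledge, no Poisson limit was known for Bernoulli potentials when $W\ge2$ or $d\ge2$.

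### New results

**Theorem A (strips).** *Let $W$ and $\mu$ be arbitrary. Let $E_n^0<\dots<E_n^s$ all tend to some $E\in\mathbb R$, put $I_n^i=(E_n^{i-1},E_n^i]$, and suppose $nW\nu(I_n^i)\to t_i\in(0,\infty)$. Then the counts $\mathcal N_{\Lambda_n}(I_n^i)$ converge jointly to independent Poisson variables with means $t_i$.*

Suitable choices of endpoints give the following consequences.

* If $E_n\to E\in\operatorname{int}\Sigma$, then $\xi_{n,E_n}\Rightarrow\Pi$. If $0<N'(E)<\infty$, the linear rescaling at $E$ also converges to $\Pi$. This contains both parts of Han's theorem.
* If $N(E')>N(E)$ for all $E'>E$, the unfolded eigenvalues above $E$ converge to $\Pi$ on a half-line, and likewise from the left. Every $E\in\Sigma$ is covered from at least one side.
* If $\mu$ is bounded below, the lowest eigenvalue satisfies $nW\,N(\lambda_1)\Rightarrow\operatorname{Exp}(1)$.

On the lattice, we say that $H$ is *localized in a compact interval $J$* if the following two conditions hold.

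**(L1)** Almost surely, $H$ has pure point spectrum in $J$, and every eigenfunction with eigenvalue in $J$ decays exponentially.

**(L2)** There are $\alpha\in(0,1)$ and $\gamma,\kappa>0$ with the following property. For every large dyadic $L$ there is a cube $Q_L\subset\tilde Q_L\subset Q_{2L}$ such that, for each $E\in J$, with probability at least $1-L^{-\kappa}$ the matrix $G=(H_{\tilde Q_L}-E)^{-1}$ satisfies
$$\|G\|\le e^{L^\alpha},\qquad |G(x,y)|\le e^{-\gamma L}\quad\text{for }|x-y|\ge L/2.$$

These are the usual conclusions of multiscale analysis. For the Bernoulli model they hold near the bottom of the spectrum by [DS, Theorems 1.1 and 1.4], [LZ, Theorems 1.1 and 3.1] and [LLZ, Theorem 1.1 and §4]. The operator $-\Delta+V$ in those papers is unitarily equivalent to $H+2d$.

**Theorem B (all dimensions).** *Let $\mu$ have compact support, and let $H$ on $\mathbb Z^d$ be localized in $J$, with $\nu(J)>0$.*

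1. *Almost surely, every eigenvalue in $J$ is simple.*
2. *Almost surely, every eigenvalue $\lambda\in J$ satisfies $N(\lambda+\delta)-N(\lambda-\delta)=O(|\log\delta|^{-p})$ as $\delta\to0$, for every $p$.*
3. *There are sets $J_n\subset J$ with $\nu(J\setminus J_n)\to0$ such that $\xi_{n,E_n}\Rightarrow\Pi$ for every choice of $E_n\in J_n$.*

**Theorem C (level spacings).** *Let $J$ be any compact interval on the strip, or as in Theorem B on the lattice. Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $H_{\Lambda_n}$ in $J$, and put $s_j=|\Lambda_n|(N(\lambda_{j+1})-N(\lambda_j))$. For every $t>0$,*
$$|\Lambda_n|^{-1}\#\{j:s_j>t\}\longrightarrow\nu(J)e^{-t}\quad\text{in probability.}$$

Theorem B does not assert convergence at each fixed energy, and no rates are claimed.

The main task in both models is to exclude two close eigenvalues in one region. On the strip, a change of one site cannot remove both eigenvalues from an interval. This interlacing idea comes from [CGK]. We show that such changes produce far more configurations than they start from. On the lattice, we apply the maximal ergodic theorem to random resampling of the potential. The subdivision into independent boxes follows [Mo, Mi, GK1].

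## 2. A Poisson criterion

Let $\mathcal Q$ be a family of disjoint boxes in $\Lambda$. For a Borel set $I$, define
$$\begin{aligned}\operatorname{err}(I)={}&\mathbb E\Big|\mathcal N_\Lambda(I)-\sum_{Q\in\mathcal Q}\mathcal N_Q(I)\Big|+\Big|\sum_Q\mathbb E\mathcal N_Q(I)-|\Lambda|\nu(I)\Big|\\&+\sum_Q\mathbb E(\mathcal N_Q(I)-1)_++\sum_Q(\mathbb E\mathcal N_Q(I))^2.\end{aligned}$$
Put $I_u(a,b)=N^{-1}\big(u+(a,b]/|\Lambda|\big)$, and let $\mathcal U$ be the image of $J$ under $N$. Thus $|\mathcal U|=\nu(J)$.

**Lemma 1.** (a) *Let $I$ be the disjoint union of $I^1,\dots,I^s$. On $[0,1]^s$, the generating function of $(\mathcal N_\Lambda(I^i))_i$ differs from that of independent Poisson variables with means $|\Lambda|\nu(I^i)$ by at most $\operatorname{err}(I)+\sum_i\operatorname{err}(I^i)$.*

(b) *Suppose that for each $t>0$ there are families $\mathcal Q_n$ in $\Lambda_n$ with $\max|Q|=o(|\Lambda_n|)$ such that $\operatorname{err}(I_u(0,t))\to0$ in measure on $\mathcal U$. Then Theorem C holds.*

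*Proof.* (a) For $z_i\in[0,1]$,
$$\Big|\prod_iz_i^{\mathcal N_Q(I^i)}-1+\sum_i(1-z_i)\mathcal N_Q(I^i)\Big|\le(\mathcal N_Q(I)-1)_+.$$
Take expectations, use $|e^{-y}-1+y|\le y^2$ for $y\ge0$, and multiply over the independent boxes.

(b) Write $I_u=I_u(0,t)$ and $\Phi=\int_{\mathcal U}1\{\mathcal N_\Lambda(I_u)=0\}\,du$. By (a), $\mathbb E\Phi\to|\mathcal U|e^{-t}$. For $|u-u'|>t/|\Lambda|$,
$$\operatorname{err}(I_u\cup I_{u'})\le2\operatorname{err}(I_u)+2\operatorname{err}(I_{u'})+\sum_Q\mathbb E\,\mathcal N_Q(I_u)\mathcal N_Q(I_{u'}).$$
The double integral of the last sum is at most $t^2\sum|Q|^2/|\Lambda|^2\to0$. So (a) also gives $\mathbb E\Phi^2\to|\mathcal U|^2e^{-2t}$.

Up to the two end gaps in $\mathcal U$, whose lengths tend to zero, $\Phi$ equals $|\Lambda|^{-1}\sum_j(s_j-t)_+$. These convex functions of $t$ therefore converge in probability to $\nu(J)e^{-t}$. By convexity, their derivatives converge too. ∎

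## 3. Strips

Write $\iota(T)$ for the number of negative eigenvalues of a symmetric matrix $T$. We use two facts about $T'=T+t\,ee^{\mathsf T}$ with $t\ne0$.

**(R1)** By interlacing, $\iota(T')-\iota(T)\in\{0,-\operatorname{sgn}t\}$. Hence adding the same rank-one matrix to $T^+$ and $T^-$ changes $\iota(T^+)-\iota(T^-)$ by at most one.

**(R2)** If $e\not\perp\ker T$, then $\ker T'=\ker T\cap e^\perp$ and $\iota(T')=\iota(T)+1_{t<0}$.

For (R2), pair the equation $T'w=0$ with $\ker T$ to identify the kernel. The rank thus rises by one, and interlacing determines the index.

### 3.1 Additivity of counts

We index restrictions by intervals of columns. Call $E$ *regular* if almost surely it is not an eigenvalue of any $H_{[1,\ell]}$. All but countably many energies are regular.

For regular $E$, let $m_\ell(E)$ be the first diagonal block of $(H_{[1,\ell]}-E)^{-1}$. Let $\tilde m_k(E)$ be its mirror image for $[-k,-1]$. If $I=(E^-,E^+]$ has regular endpoints, taking Schur complements gives
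$$\mathcal N_{[-k,\ell]}(I)=\mathcal N_{[-k,-1]}(I)+\mathcal N_{[1,\ell]}(I)+\iota(S(E^+))-\iota(S(E^-)),\tag{1}$$
where $S(E)=A+V_0-E-\tilde m_k(E)-m_\ell(E)$.

**Lemma 2.** *For every real $E$ there is a random symmetric matrix $m=m(V_1,V_2,\dots)$ such that:*

(a) *$m=(A+V_1-E-m(V_2,V_3,\dots))^{-1}$ almost surely;*

(b) *$m_{\ell_n}(E_n)\to m$ in probability whenever $\ell_n\to\infty$ and $E_n\to E$ are regular;*

(c) *$\sup_B\mathbb P\big(\operatorname{dist}(0,\operatorname{spec}(B-m))\le\varepsilon\big)\to0$ as $\varepsilon\to0$, where $B$ ranges over symmetric matrices.*

*Proof.* Solutions of $Hu=Eu$ satisfy $(u_{j-1},u_j)=g_j(u_j,u_{j+1})$, where
$$g_j=g(V_j)=\begin{pmatrix}E-A-V_j&-1\\1&0\end{pmatrix}.$$
Let $G$ be the Zariski closure of the semigroup these matrices generate. It is a group, and we first check that $G=\mathrm{Sp}(2W,\mathbb R)$.

Let $\Xi$ be the set of vectors all of whose symplectic transvections lie in $G$. It is a closed $G$-invariant cone. If a subspace $U\subset\Xi$ is not symplectically orthogonal to $\zeta\in\Xi$, then applying these transvections gives $U+\mathbb R\zeta\subset\Xi$.

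Since $g(V')g(V)^{-1}=\left(\begin{smallmatrix}1&V-V'\\0&1\end{smallmatrix}\right)$, the cone $\Xi$ contains $(\delta_a,0)$ for each $a$. It therefore contains $(0,\delta_a)$ and $((E-A-V)\delta_a,\delta_a)$. These vectors span $\mathbb R^{2W}$, and their non-orthogonality graph is connected. So $\Xi=\mathbb R^{2W}$, and transvections generate the symplectic group.

By Goldsheid–Margulis [GM], a Zariski dense semigroup in $\mathrm{Sp}(2W,\mathbb R)$ is strongly irreducible and contracting on the span of the Lagrangian $W$-vectors. For such iid products, with no moment assumption, there is a random direction $Z$ such that $g_1\cdots g_\ell z\to Z$ in probability, uniformly in the direction $z$. Moreover, $Z$ lies in any given hyperplane with probability zero [BL, Chapter III, Proposition 2.3 and Theorem 4.3].

Thus $Z$ is a Lagrangian subspace, almost surely transverse to any given one. In particular $Z=\Gamma(m):=\{(u,-mu)\}$ for a symmetric $m$. Part (a) is the identity $Z(V_1,V_2,\dots)=g_1Z(V_2,\dots)$.

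For (b), fix a large $\ell$. Then $\Gamma(m_{\ell_n}(E_n))$ is the image, under $g_1\cdots g_\ell$ at energy $E_n$, of a Lagrangian independent of $V_1,\dots,V_\ell$. Let $n\to\infty$, then let $\ell\to\infty$ using the uniformity in $z$.

If (c) fails, take offending $B_k$ and $\varepsilon_k\to0$ with $\Gamma(B_k)\to Z_0$. With positive probability, infinitely many of the events occur. Then $Z\cap Z_0\ne0$, a contradiction. ∎

Parts (b) and (c) imply
$$\sup_B\mathbb P\big(\iota(B-m_{\ell_n}(E_n))\ne\iota(B-m)\big)\to0.\tag{2}$$

**Lemma 3.** *Let $I_n$ have regular endpoints tending to $E$, and let $r_n\to\infty$. Uniformly in $k,\ell\ge r_n$,*
$$\mathbb E\big|\mathcal N_{[-k,\ell]}(I_n)-\mathcal N_{[-k,-1]}(I_n)-\mathcal N_{[1,\ell]}(I_n)\big|\to0,$$
$$\mathbb E\mathcal N_{[1,\ell]}(I_n)-(\ell+1)W\nu(I_n)\to0.$$

*Proof.* By Lemma 2, both matrices $S(E_n^\pm)$ in (1) converge in probability to the same almost surely invertible matrix. Their indices differ by at most $W$. This proves the first limit, with a uniform error $\varepsilon_n\to0$.

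Put $e(\ell)=\mathbb E\mathcal N_{[1,\ell]}(I_n)/(\ell+1)$. Then $|e(2\ell+1)-e(\ell)|\le\varepsilon_n/(2\ell+2)$. Iterating gives $|e(\ell)-W\nu(I_n)|\le\varepsilon_n/(\ell+1)$. ∎

### 3.2 Solutions with many zeros

This subsection is deterministic. Let $\mathcal X=[1,L]\times[1,W]$. Fix $E$ and numbers $v_x^0<v_x^1$ for $x\in\mathcal X$. A word $\omega\in\{0,1\}^{\mathcal X}$ selects the potential $v_x=v_x^{\omega_x}$. An *$\omega$-solution* is a vector $(u_0,\dots,u_{L+1})$ satisfying $Hu=Eu$ on $\mathcal X$.

Write $\omega^x$ for $\omega$ with the bit at $x$ flipped. For a set $X$ of words, let $X^+$ consist of $X$ and all its single flips. Let $\mathcal Y_\theta$ be the set of words having a nonzero solution that vanishes on at least $\theta|\mathcal X|$ sites of $\mathcal X$.

**Lemma 4.** *For all $\theta\in(0,1)$ and $K\ge1$ there is $L=L(W,\theta,K)$ such that $|X^+|\ge K|X|$ for every $X\subset\mathcal Y_\theta$.*

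*Proof.* Identify solutions with their data $(u_0,u_1)$. Let $e_x=e_x^\omega$ be the nonzero functional $u\mapsto u(x)$.

*Step 1: the effect of a flip.* For $x=(j,a)$, let $\chi_x$ be the $\omega$-solution equal to $0$ on column $j$ and to $\delta_a$ on column $j+1$. Suppose the flip at $x$ changes $v_x$ by $t$. It leaves $e_y$ unchanged for $y$ in columns $\le j$. In columns $\ge j$ it replaces $e_y$ by $\tau_xe_y$, where
$$\tau_x\phi=\phi-t\,\phi(\chi_x)e_x.$$

We claim that for every proper nonzero subspace $U$ of functionals, any three consecutive columns $j,j+1,j+2$ contain a site $x$ for which the $\tau_x$-orbit of $U$ is infinite.

Since $e_x(\chi_x)=0$, we have $\tau_x^k\phi=\phi-kt\,\phi(\chi_x)e_x$. So if all these orbits are finite, then $e_x\in U$ whenever $U$ does not annihilate $\chi_x$. The $\chi_x$ from two consecutive columns span all solutions, so some $e_x$ lies in $U$. Now
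$$\chi_{(i,a)}(i\pm1,a)=\pm1,\qquad\chi_{(j,a)}(j+2,b)=-A_{ba}\quad(b\ne a).$$
Membership in $U$ therefore spreads along rows and along the connected graph of $A$. Thus $U$ contains $e_x$ for every site of the three columns, so it is not proper. This proves the claim.

*Step 2: a repeated subspace.* Set $\ell_0=4$, $\ell_{i+1}=4^{h_i}\ell_i$ and $L=\ell_{2W}$, where $h_i$ is a large integer depending on $\ell_i,W,\theta,K$. At level $i$, partition the columns into consecutive blocks of length $\ell_i$. Suppose that $X\subset\mathcal Y_\theta$ and $|X^+|<K|X|$.

For $\omega\in X$, choose a nonzero solution whose zero set $Z\subset\mathcal X$ has size at least $\theta|\mathcal X|$. For a block $B$, put $U(B)=\operatorname{span}\{e_x:x\in Z\cap B\}$. This space has dimension less than $2W$. Call $B$ *saturated* if $U(B)$ is nonzero and equals the space of its parent block.

The spaces of the $2W+1$ nested blocks containing a point of $Z$ cannot increase strictly. So saturated blocks cover $Z$. By averaging, there is a block $P$, at some level $i+1$, whose fraction of saturated children has mean at least $\vartheta=\theta/(2W)$ over $\omega\in X$. Put $h=h_i$ and $M=2^{W\ell_i}$.

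For any word $\omega$ and any child $B$ of $P$, let $f_B^\omega$ be the indicator of the set of proper nonzero subspaces spanned by subsets of $\{e_x^\omega:x\in B\}$. Then $\|f_B^\omega\|_1\le M$, for counting measure on subspaces. For a union $D$ of children, let $f_D^\omega$ be the average of their functions.

*Step 3: comparing left and right.* Choose a random dyadic subinterval $D$ of $P$: first a uniform generation in $\{0,\dots,h-1\}$, then a uniform interval of that generation. Its left and right halves $D^-,D^+$ each contain at least $2^h$ children. Put $\delta_D(\omega)=\|f_{D^-}^\omega-f_{D^+}^\omega\|_\infty$. Orthogonality of dyadic martingale differences in $\ell^2$ gives
$$\mathbb E_D\,\delta_D(\omega)\le2\sqrt{M/h}\qquad\text{for every word }\omega.\tag{3}$$
Evaluating at $U(P)$ shows that $\|f_D^\omega\|_\infty$ has mean at least $\vartheta$ over $D$ and $\omega\in X$.

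Fix $D$ and $\omega$, and put $f=f_D^\omega$. Apply Step 1 to a subspace $U$ maximizing $f$ and to the first three columns of $D^+$. For the resulting site $x$, let $\varepsilon=\|f-f\circ\tau_x^{-1}\|_\infty$. Summing $f$ over the infinite orbit of $U$ gives $M\ge\sum_{k\ge0}(\|f\|_\infty-k\varepsilon)_+$. Hence $\varepsilon\ge\|f\|_\infty^2/(2M)$.

The flip at $x$ leaves $f_{D^-}$ unchanged. It composes the function of every child of $D^+$, except possibly the first, with $\tau_x^{-1}$. Therefore
$$\frac{\|f_D^\omega\|_\infty^2}{2M}\le\varepsilon\le\delta_D(\omega)+\delta_D(\omega^x)+2^{-h}.$$
For fixed $D$ there are only $3W$ possible sites $x$. Sum over $\omega\in X$, average over $D$, and apply (3) on $X^+$. With Jensen's inequality this gives
$$\frac{\vartheta^2}{2M}\le2(3W+1)K\sqrt{M/h}+2^{-h},$$
which is false for large $h$. ∎

### 3.3 Double counts are relatively rare

Fix $E$, and let $m$ be as in Lemma 2. Let $V^{(a)}$ be $V_0$ with its first $a$ diagonal entries replaced by zero.

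**Lemma 5.** *For every $\eta\in(0,1)$ there is $\kappa_0\in(0,1)$ with the following property. For all $1\le a\le W$, all $k\in\mathbb Z$ and all symmetric $B^\pm$, the variable*
$$F=k+\iota(B^++V^{(a)}-m)-\iota(B^-+V^{(a)}-m)$$
*satisfies $\mathbb P(F\ge2)\le\eta\,\mathbb P(F\ne0)$ whenever $\mathbb P(F\ne0)\le\kappa_0$.*

*Proof.* Otherwise there are such variables $F_n$ with
$$\mathbb P(F_n\ne0)\to0,\qquad\mathbb P(F_n\ge2)>\eta\,\mathbb P(F_n\ne0).$$
Eventually $|k|\le W$, so we may take $a$ and $k$ constant.

We use a Bernoulli decomposition, as in [AGKW]. Choose $c$ with $p=\mu((c,\infty))\in(0,1)$. Write $v_x=v_x^{\omega_x}$, where $v_x^0$ and $v_x^1$ have law $\mu$ conditioned on $(-\infty,c]$ and $(c,\infty)$, $\omega_x$ is Bernoulli$(p)$, and all are independent. Put
$$\varrho=\max\Big(\frac p{1-p},\frac{1-p}p\Big),\qquad K=\frac{6\varrho}\eta,\qquad\theta=\frac1{6K},\qquad L=L(W,\theta,3K).$$

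By Lemma 2(a) and Schur complements, $F_n=k+\iota(T_n^+)-\iota(T_n^-)$. Here $T_n^\pm$ is block tridiagonal on columns $0,\dots,L+1$, with identity off-diagonal blocks. Its diagonal blocks are $B_n^\pm+V^{(a)}$, then $A+V_j-E$ for $1\le j\le L$, and finally a matrix $B'$ depending only on the columns beyond $L$. We use this formula to define $F_n$ for all values of the variables.

*Step 1: a set with small expansion.* By (R1), if $F_n\ge2$, then $F_n\ne0$ after any one site is resampled. So for an event $\mathcal D$ depending only on the data at one site in columns $0,\dots,L$,
$$\mathbb P(F_n\ge2,\mathcal D)\le\mathbb P(\mathcal D)\,\mathbb P(F_n\ne0).$$
We may therefore confine $V^{(a)}$ to a fixed compact set, and each $(v_x^0,v_x^1)$ to a fixed compact subset of $\{v^0<v^1\}$, while losing at most $\frac\eta2\mathbb P(F_n\ne0)$ from $\mathbb P(F_n\ge2)$.

Now condition on everything except $\omega\in\{0,1\}^{\mathcal X}$. For some confined values in the support, the set $X=\{\omega:F_n\ge2\}$ satisfies $\mathbb P(X^+)<\frac2\eta\mathbb P(X)$, since $F_n\ne0$ on $X^+$. Along a subsequence, $X$ does not depend on $n$.

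Split $X$ into layers according to the number of ones. Each word lies in the neighbourhoods of at most three layers, and a flip changes the probability of a word by a factor at most $\varrho$. So some layer $X_1$ satisfies
$$|X_1^+|<K|X_1|.\tag{4}$$

*Step 2: compactness.* For symmetric $B$, put $\beta(B)=B(1+|B|)^{-1}$ and $R=(1-|\beta(B)|)^{1/2}$. Then $RBR=\beta(B)$.

Let $\mathcal R$ be block diagonal, with the factors $R$ belonging to $B_n^\pm$ and $B'$ at the two ends and identity blocks between. The matrix $\hat T_n^\pm=\mathcal RT_n^\pm\mathcal R$ has the same index as $T_n^\pm$. It is a continuous function of $\beta(B_n^\pm)$ and
$$z=\big(V^{(a)},(v_x)_{x\in\mathcal X},\beta(B')\big),$$
and this function extends continuously to the compact range $\|\beta\|\le1$.

Pass to a subsequence along which $\beta(B_n^\pm)$ and all the conditioned values, with $\beta(B')$ in place of $B'$, converge. We obtain limits $z(\omega)$ and $\hat T^\pm(\omega)$ for every word. Let $i_\pm(\omega)$ and $d_\pm(\omega)$ be the index and nullity of $\hat T^\pm(\omega)$.

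A kernel vector $w$ gives an $\omega$-solution $\mathcal Rw$ for the limiting values $v_x^0<v_x^1$. It agrees with $w$ on $\mathcal X$. This solution is nonzero if $w\ne0$. Indeed, if $\mathcal Rw=0$, then both $R$ and $\beta$ annihilate each end block of $w$, whereas $R^2+|\beta|=1$.

Every matrix close to $\hat T^\pm(\omega)$ has index in $[i_\pm,i_\pm+d_\pm]$. Hence
$$k+i_++d_+-i_-\ge2\qquad\text{on }X.\tag{5}$$
Each $z(\omega)$ lies in the support of the law of $z$, and this law does not depend on $n$. Since $\mathbb P(F_n\ne0)\to0$, there are points $z_n\to z(\omega)$ at which $F_n=0$. Hence
$$k+i_+-i_--d_-\le0\qquad\text{for every word.}\tag{6}$$

*Step 3: simple kernels.* Suppose $\omega\in X$ and $d_\pm\le1$. Then (5) and (6) force $d_\pm=1$ and $k+i_+-i_-=1$.

If both kernel vectors were nonzero at some $x\in\mathcal X$, then by (R2) the word $\omega^x$ would have $d_\pm=0$ and $k+i_+-i_-=1$. This contradicts (6). So one of the two vectors vanishes on at least half of $\mathcal X$, and $\omega\in\mathcal Y_\theta$.

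Consequently, a subset $X_2\subset X_1$ with $|X_2|\ge|X_1|/3$ lies in one of the three sets
$$\mathcal Y_\theta,\qquad\{d_+\ge2\}\setminus\mathcal Y_\theta,\qquad\{d_-\ge2\}\setminus\mathcal Y_\theta.$$
By (4), $|X_2^+|<3K|X_2|$. Lemma 4 excludes the first set.

*Step 4: multiple kernels.* In the other two cases, fix the relevant sign. Count the pairs $(\omega,x)\in X_2\times\mathcal X$ such that $\ker\hat T(\omega)$ does not vanish identically at $x$. Since $\omega\notin\mathcal Y_\theta$, there are at least $|X_2||\mathcal X|/2$ of them.

For such a pair, (R2) shows that $\ker\hat T(\omega^x)$ is a nonzero subspace of $\ker\hat T(\omega)$ that vanishes at $x$. Its common zero set has fewer than $\theta|\mathcal X|$ sites, and is determined by the word $\omega^x$. Thus each word arises as $\omega^x$ from at most $\theta|\mathcal X|$ pairs. This gives $|X_2^+|\ge|X_2|/(2\theta)=3K|X_2|$, a contradiction. ∎

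The next proposition replaces Minami's estimate.

**Proposition 6.** *For all $E$ and $\eta\in(0,1)$ there is $h_0>0$ such that the following holds. Let $I_n$ have regular endpoints tending to $E$, let $\ell=\ell_n\to\infty$, and suppose $\ell W\nu(I_n)\to h\le h_0$. Then $\mathcal N=\mathcal N_{[1,\ell]}(I_n)$ satisfies*
$$\limsup_n\mathbb E[\mathcal N;\mathcal N\ge2]\le7W\eta h.$$

*Proof.* Put $\kappa_1=\eta\kappa_0/2$ and $h_0=\eta\kappa_1/2$. All counts below are in $I_n$. Reveal the sites one at a time, column by column, with filtration $\mathcal G_i$. Define
$$p_i=\mathbb P(\mathcal N\ge1\mid\mathcal G_i),\qquad q_i=\mathbb P(\mathcal N\ge2\mid\mathcal G_i),\qquad\tau=\inf\{i:p_i\ge\kappa_1\}.$$
By (R1), $q_i\le p_{i-1}$. By Lemma 3, $p_0\le h+o(1)<\kappa_1$. Let $\ell'=\ell-\lfloor\sqrt\ell\rfloor$.

*The event $\tau>\ell'W$.* Lemma 3 gives $\mathbb E|\mathcal N-\mathcal N_{[1,\ell']}|\to0$. On this event, $\mathcal N=0$ has conditional probability at least $1/2$ given $\mathcal G_{\ell'W}$, while $\mathcal N_{[1,\ell']}$ is known. Hence
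$$\mathbb E[\mathcal N;\tau>\ell'W]\le3\,\mathbb E|\mathcal N-\mathcal N_{[1,\ell']}|\to0.$$

*The event $\tau\le\ell'W$.* Condition on $\mathcal G_\tau$, and let $(j,a)$ be the last revealed site. Apply (1) at column $j$. The right piece has mean count at most $h+o(1)$. By (2), replacing its two boundary matrices by $m$ changes the indices with probability $o(1)$. These errors are uniform in the revealed data.

So for large $n$ there is a variable $F$ which, conditionally, has the form in Lemma 5, with $k=\mathcal N_{[1,j-1]}$, and
$$\mathbb P(\mathcal N\ne F\mid\mathcal G_\tau)\le\eta\kappa_1\le\eta p_\tau.$$
If $p_\tau<\kappa_0/2$, then $\mathbb P(F\ne0\mid\mathcal G_\tau)\le2p_\tau<\kappa_0$, and Lemma 5 gives $q_\tau\le3\eta p_\tau$. If $p_\tau\ge\kappa_0/2$, then $q_\tau\le p_{\tau-1}<\kappa_1\le\eta p_\tau$.

Since $p_{\tau-1}<1$, the first $j-1$ columns are compatible with $\mathcal N=0$. By (1), $\mathcal N_{[1,j-1]}\le W$, and so $\mathcal N\le2W+\mathcal N_{[j+1,\ell]}$. Therefore
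$$\mathbb E[\mathcal N1_{\mathcal N\ge2}\mid\mathcal G_\tau]\le2Wq_\tau+\eta\kappa_1\le7W\eta p_\tau.$$
Finally, $\mathbb E[p_\tau;\tau\le\ell'W]\le p_0\le h+o(1)$. ∎

### 3.4 Proof of Theorems A and C on the strip

Let $I_n$ be half-open intervals shrinking to $E$, with $nW\nu(I_n)\to t$. Form $\mathcal Q$ by deleting $M-1$ equally spaced columns from $\Lambda_n$. By right continuity, we may move the endpoints slightly to the right to make them regular, changing $\operatorname{err}(I_n)$ by $o(1)$.

For each $\eta$ and all large $M$, Lemma 3 and Proposition 6 give
$$\limsup_n\operatorname{err}(I_n)\le7W\eta t+t^2/M.$$
Thus $\lim_M\limsup_n\operatorname{err}(I_n)=0$. Apply this to each $I_n^i$ and to their union. Lemma 1(a) proves Theorem A.

For all but countably many $u$, the windows $I_u(0,t)$ shrink to a point. Apply Fatou's lemma to $\min(\operatorname{err},1)$ and let $M\to\infty$ sufficiently slowly with $n$. This verifies the hypothesis of Lemma 1(b). ∎

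## 4. The lattice

Assume the hypotheses of Theorem B. Now $\omega\in(\operatorname{supp}\mu)^{\mathbb Z^d}$ denotes the potential itself, and $\mathcal F_r$ is generated by its values in $Q_r$. Eigenfunctions are real. For eigenpairs $(\lambda,\psi)$ at $\omega$ and $(\lambda',\psi')$ at $\omega'$,
$$(\lambda'-\lambda)\langle\psi,\psi'\rangle=\sum_x(\omega'_x-\omega_x)\psi(x)\psi'(x).\tag{7}$$
We also use the elementary cone property (see [LZ, §2]). The eigenvalue equation at an outward neighbour of $x$ gives
$$|\psi(x)|\le e^b\max\{|\psi(y)|:|x|+1\le|y|\le|x|+2\},\tag{8}$$
with $b=b(d,\mu,J)>0$.

### 4.1 A resampling inequality

Choose $c_0>0$ such that $\mu\{v:|v-a|\ge c_0\}\ge c_0$ for every real $a$. The point of the next lemma is that the sets $S$ may be sparse and may depend arbitrarily on $\omega$.

**Lemma 7.** *Let $F$ be a finite set of sites disjoint from $Q_r$, and let $\mathcal A,\mathcal B,\Omega_0$ be events. Suppose that each $\omega\in\mathcal A$ has sets $\emptyset\ne S\subset S^*\subset F$, with $|S^*|\le2|S|$, and the following property. Whenever*

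* *$\omega''\in\Omega_0$ differs from $\omega$ only on $F\setminus S^*$, and*
* *$\omega'\in\Omega_0$ differs from $\omega''$ only at one site of $S$, by at least $c_0$,*

*we have $\omega'\in\mathcal B$. Then*
$$\mathbb P(\mathcal A\mid\mathcal F_r)\le C_\mu\big[\mathbb P(\mathcal B\mid\mathcal F_r)+\mathbb P(\Omega_0^c\mid\mathcal F_r)\big].$$

*Proof.* Resample each site of $F$ independently at rate one. Let $\omega_t$ be the process and $P_t$ its semigroup, which preserves $\mathbb P(\cdot\mid\mathcal F_r)$.

Start from $\omega\in\mathcal A$, put $s=|S^*|$, and let $1/(2s)\le t\le1/s$. Consider the event that exactly one site of $S^*$ has been resampled, that it lies in $S$, and that its value has moved by at least $c_0$. This event has probability at least
$$|S|(1-e^{-t})e^{-st}c_0\ge c_0/(8e).$$

Let $\omega''$ be $\omega_t$ with the original values restored on $S^*$. Its law is that of $\omega_t$ conditioned on no resampling in $S^*$, an event of probability at least $1/e$. So $\omega''\notin\Omega_0$ has probability at most $e\,P_t1_{\Omega_0^c}(\omega)$.

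With $f=1_{\mathcal B}+(1+e)1_{\Omega_0^c}$, the hypothesis now gives $P_tf(\omega)\ge c_0/(8e)$. Hence
$$\sup_{T>0}\frac1T\int_0^TP_tf\,dt\ge\frac{c_0}{16e}\qquad\text{on }\mathcal A.$$
By the Hopf–Dunford–Schwartz maximal theorem [DuS, §VIII.7], this maximal operator has weak type $(1,1)$ with an absolute constant. The claim follows. ∎

### 4.2 Simplicity and stability

A *branch* is a Borel choice of an eigenvalue $\lambda(\omega)\in J$ on an event $\Omega_0$ of positive probability. The eigenprojection $1_{\{\lambda\}}(H_\omega)$ is Borel in $(\omega,\lambda)$. So, by the Lusin–Novikov theorem, countably many branches almost surely list all eigenvalues in $J$ without repetition.

To *refine* a branch is to partition its domain into countably many events and discard null sets. Refining makes any finite measurable constant uniform, and makes any map into a separable metric space nearly constant. It suffices to prove almost sure statements on each piece.

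After refining, there is a fixed site $x_0$ and an eigenfunction $\psi=\psi_\omega$, proportional to $1_{\{\lambda\}}(H_\omega)\delta_{x_0}$, with
$$\psi(x_0)=1,\qquad|\psi(x)|\le Ce^{-c|x|},\qquad\tfrac12\le\langle\psi_\omega,\psi_{\omega'}\rangle\le C\quad(\omega,\omega'\in\Omega_0).\tag{9}$$
Constants may depend on the branch. Define
$$\lambda_r=\mathbb E[\lambda1_{\Omega_0}\mid\mathcal F_r]\big/\mathbb P(\Omega_0\mid\mathcal F_r),$$
with a fixed value in $J$ if the denominator vanishes. Applying (7) and (9) to configurations that agree on $Q_r$ gives
$$|\lambda-\lambda_r|\le Ce^{-cr}\qquad\text{almost surely on }\Omega_0.\tag{10}$$

Fix $\beta\in(\alpha,1)$ and put $\|u\|_*=\sup_xe^{-|x|^\beta}|u(x)|$.

**Lemma 8.** *Almost surely, each eigenvalue $\lambda\in J$ has constants $C,R$ such that*
$$\|u\|_*\le C\big(\|(H-\lambda)u\|_\infty+\max_{Q_R}|u|\big)\qquad\text{whenever }\|u\|_*<\infty.\tag{11}$$
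*Moreover, every solution of $Hu=\lambda u$ with $\|u\|_*<\infty$ lies in $\ell^2$.*

*Proof.* Work on a branch. For dyadic $L$, consider the boundedly many cubes $z+\tilde Q_L$ with $z\in L\mathbb Z^d$ and $4L\le|z|\le8L$. They are disjoint from $Q_L$, so their potentials are independent of $\lambda_L$.

By Borel–Cantelli, for all large $L$ these cubes satisfy the bounds in (L2) at energy $\lambda_L$. By (10), replacing $\lambda_L$ by $\lambda$ changes their resolvents by $O(e^{2L^\alpha-cL})$.

Every $x$ with $4L\le|x|\le8L$ is within $L/2$ of such a $z$. The resolvent formula in that cube gives, for large $L$,
$$|u(x)|\le CL^de^{L^\alpha}\|(H-\lambda)u\|_\infty+e^{-c'L}\max_{Q_{11L}}|u|.$$
The last term is at most $e^{-c'L/2}\|u\|_*$. This proves the decay of solutions. Multiplying by $e^{-|x|^\beta}$ and absorbing that term proves (11). ∎

**Proof of Theorem B(1).** By (11), restriction to $Q_R$ is injective on the eigenspace, so multiplicities are finite. Suppose a branch has eigenspaces $\mathcal K_\omega$ of constant dimension $k\ge2$. Refine so that any two eigenprojections are at distance less than one. The inner product then pairs any two eigenspaces nondegenerately.

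Let $r\ge|x_0|$ and $F=Q_{r+2}\setminus Q_r$. For $\omega\in\Omega_0$, let $S=S^*$ be the set of sites in $F$ where $\mathcal K_\omega$ does not vanish identically. It is nonempty by (8). We claim that no pair $\omega'',\omega'$ as in Lemma 7 exists.

The change from $\omega$ to $\omega''$ occurs where $\mathcal K_\omega$ vanishes. So (7) gives $\lambda''=\lambda$, and comparing dimensions gives $\mathcal K_{\omega''}=\mathcal K_\omega$.

Now let $\omega'$ differ from $\omega''$ at $x\in S$. As a bilinear form on $\mathcal K_{\omega''}\times\mathcal K_{\omega'}$, the right side of (7) has rank at most one. The left side has rank $k$ unless $\lambda'=\lambda$. Hence $\lambda'=\lambda$, and $\mathcal K_{\omega'}$ vanishes at $x$. It follows that $\mathcal K_{\omega'}\subset\mathcal K_{\omega''}$, so these spaces are equal. This contradicts $x\in S$.

Lemma 7 with $\mathcal A=\Omega_0$ and $\mathcal B=\emptyset$ gives
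$$\mathbb P(\Omega_0\mid\mathcal F_r)\le C_\mu\,\mathbb P(\Omega_0^c\mid\mathcal F_r).$$
Letting $r\to\infty$ contradicts Lévy's zero–one law on $\Omega_0$. ∎

Simplicity lets us replace $\max_{Q_R}|u|$ in (11) by $|u(x_0)|$. Otherwise there would be $u_n$ with $\|u_n\|_*=1$, $\|(H-\lambda)u_n\|_\infty\to0$ and $u_n(x_0)\to0$. By Lemma 8, a pointwise subsequential limit is a multiple of $\psi$. It vanishes at $x_0$, so it is zero, contradicting (11).

The best constant in the new inequality for $u\in\ell^2$ is measurable. Refine so that it is uniformly bounded.

For $\omega,\omega'\in\Omega_0$, the function $u=\psi'-\psi$ vanishes at $x_0$ and satisfies
$$(H_{\omega'}-\lambda')u=(\lambda'-\lambda)\psi-(\omega'-\omega)\psi.$$
Bounding $\lambda'-\lambda$ by (7) and (9), we obtain the stability estimate
$$|\psi'(x)-\psi(x)|\le C_1e^{|x|^\beta}\sup\{|\psi(y)|:\omega_y\ne\omega'_y\}.\tag{12}$$

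### 4.3 Anti-concentration

**Lemma 9.** *On a branch satisfying (9) and (12), there are constants $K',C_2$ with the following property. For every integer $m\ge2$, all sufficiently large multiples $r$ of $m$, and all $E$, the event $\mathcal A_r=\Omega_0\cap\{|\lambda-E|\le e^{-K'r}\}$ satisfies*
$$\mathbb P(\mathcal A_r\mid\mathcal F_r)\le C_2\big[1/m+\mathbb P(\Omega_0^c\mid\mathcal F_r)\big].$$

*Proof.* We move the eigenvalue to many disjoint ranges of distances from $E$.

Let $M(\rho)=\max_{|x|\ge\rho}|\psi(x)|$. By (8), $M(\rho+1)\ge e^{-b}M(\rho)$ and $M(\rho)\ge e^{-b\rho}$. By (9), there is an integer $K\ge2$ with $M(K\rho)\le e^{-2b\rho}$ for all $\rho\ge1$. For $0\le i\le m$, set
$$\rho_i=r+iKr/m,\qquad R=K\rho_m,\qquad F_i=\{\rho_i\le|x|\le R\}.$$
Also set
$$K'=3b(K+1),\qquad g=2+C_1e^{R^\beta},\qquad\sigma=r^{(1+\beta)/2}.$$
Each $M(\rho_i)$ is attained in $F_i$. On $\mathcal A_r$ we have $|\lambda-E|\le e^{-br}M(\rho_i)^2$.

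The $m$ numbers $\log(M(\rho_{i-1})/M(\rho_i))$ lie in $[0,bKr/m]$ and have sum at least $br$. So at least $m/(2K)$ of them are $\ge br/(2m)$. Call these indices *drops*.

Let $\mathcal B_i\subset\Omega_0$ be the event
$$M(\rho_{i-1})\ge e^{br/(4m)}M(\rho_i),\qquad e^{-\sigma}\le\frac{|\lambda-E|}{M(\rho_i)^2}\le e^\sigma.$$
Since $M$ is nonincreasing and $\sigma=o(r)$, the events $\mathcal B_1,\dots,\mathcal B_m$ are disjoint for large $r$.

We verify the hypothesis of Lemma 7 for $F_i$, $\mathcal A_r\cap\{i\text{ is a drop}\}$ and $\mathcal B_i$. Given $\omega$ in the first event, consider the increasing nonempty sets
$$S_j=\{x\in F_i:|\psi(x)|\ge g^{-3j}M(\rho_i)\},\qquad j\ge0.$$
Some $j\le\log_2|F_i|$ has $|S_{j+1}|\le2|S_j|$. Take $S=S_j$, $S^*=S_{j+1}$ and $\theta=g^{-3j}M(\rho_i)$. Let $\omega'',\omega'$ be as in Lemma 7, differing at $x\in S$.

On $F_i\setminus S^*$ we have $|\psi|\le\theta g^{-3}$. So (12) and (7) give
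$$\max_{Q_R}|\psi''-\psi|\le\theta g^{-2},\qquad|\lambda''-\lambda|\le C|F_i|\theta^2g^{-5}.$$
In particular, $\theta/2\le|\psi''(x)|\le2M(\rho_i)$.

Applying (12) in both directions to $\omega'',\omega'$ gives $g^{-1}\le|\psi'(x)/\psi''(x)|\le g$. By (7),
$$c\,\theta^2/g\le|\lambda'-\lambda''|\le Cg\,M(\rho_i)^2.$$
Since $g^{6j+1}=e^{O(r^\beta\log r)}$, both $|\lambda''-\lambda|$ and $|\lambda-E|$ are $o(\theta^2/g)$. Hence
$$|\lambda'-E|=M(\rho_i)^2e^{O(r^\beta\log r)}.$$

Finally, $\omega$ and $\omega'$ differ only on $F_i$. By (12), their values of $M(\rho_{i-1})$ agree within a factor $g$, and so do their values of $M(\rho_i)$. Thus $\omega'\in\mathcal B_i$ for large $r$, uniformly in $E$ and $\omega$.

Summing Lemma 7 over $i$ gives
$$\frac m{2K}\,\mathbb P(\mathcal A_r\mid\mathcal F_r)\le C_\mu\big[1+m\,\mathbb P(\Omega_0^c\mid\mathcal F_r)\big].\qquad∎$$

**Proof of Theorem B(2).** By (10), there is an integer $\Gamma\ge2$ such that $|\lambda-\lambda_{\Gamma r}|\le\frac14e^{-K'r}$ on $\Omega_0$ for all $r\ge1$. Given $p$, choose $m\ge2$ with $4C_2/m\le\Gamma^{-p}$. Let $r_0$ be a large multiple of $m$, and put $r_k=\Gamma^kr_0$.

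Let $G_k\in\mathcal F_{r_k}$ be the event
$$\mathbb P(\Omega_0^c\mid\mathcal F_{r_j})\le1/m\ \ (0\le j\le k),\qquad|\lambda_{r_j}-E|\le\tfrac12e^{-K'r_{j-1}}\ \ (1\le j\le k).$$
By Lemma 9,
$$\mathbb P(G_{k+1})\le2\mathbb P(G_{k+1}\cap\Omega_0)\le2\mathbb P(G_k\cap\mathcal A_{r_k})\le\Gamma^{-p}\mathbb P(G_k).$$

Let $\Omega_1\subset\Omega_0$ be the event that $\mathbb P(\Omega_0^c\mid\mathcal F_r)\le1/m$ for all $r\ge r_0$. Up to a null set, $\Omega_1\cap\{|\lambda-E|\le\frac14e^{-K'r_k}\}\subset G_k$. So the measure $\nu_1=\mathbb P(\Omega_1,\lambda\in\cdot)$ satisfies
$$\sup_E\nu_1([E-\delta,E+\delta])=O(|\log\delta|^{-p}).$$

By the differentiation theorem for Radon measures [Ma, Theorem 2.12], the ratio $\nu([E-\delta,E+\delta])/\nu_1([E-\delta,E+\delta])$ has a finite limit for $\nu_1$-almost every $E$. This proves the assertion almost surely on $\Omega_1$. As $r_0\to\infty$, these events exhaust $\Omega_0$ up to a null set. ∎

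### 4.4 Proof of Theorems B(3) and C

The *centre* of an eigenvalue $\lambda\in J$ is the lexicographically first site maximizing the modulus of its eigenfunction. Let $\mathcal M_Q(I)$ count the eigenvalues of the infinite operator $H$ in $I\cap J$ that are centred in $Q$. Translation invariance and (L1) give
$$\mathbb E\mathcal M_Q(I)=|Q|\,\mathbb E\langle\delta_0,1_{I\cap J}(H)\delta_0\rangle=|Q|\,\nu(I\cap J).\tag{13}$$
Thus the unfolded values $N(\lambda)$ of the eigenvalues centred at one site have Lebesgue intensity on $\mathcal U$.

Let $\Lambda=\Lambda_n$. Let $\mathcal Q$ consist of disjoint cubes of side $\lfloor\sqrt n\rfloor$ covering all but $o(|\Lambda|)$ sites. Fix $a_1<a_2$, and put $I_u=I_u(a_1,a_2)$, $w=(a_2-a_1)/|\Lambda|$ and $p=5d$.

**Step 1: matching.** We show that for $Q=\Lambda$ and for $Q\in\mathcal Q$,
$$\int_{\mathcal U}\mathbb E|\mathcal N_Q(I_u)-\mathcal M_Q(I_u)|\,du=o(|Q|/|\Lambda|).\tag{14}$$

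Call an eigenvalue $\lambda\in J$ with centre $x$ and unit eigenfunction $\varphi$ *$R$-tame* if
$$|\varphi(y)|\le Re^{-|y-x|/R}\ \text{ for all }y,\qquad N(\lambda+\delta)-N(\lambda-\delta)\le R|\log\delta|^{-p}\ \text{ for }\delta<\tfrac12.$$
By (L1), part (2) and (13), the mean number $\varepsilon_R$ of non-tame eigenvalues per site tends to zero as $R\to\infty$.

Let $\ell$ be the side of $Q$. Consider the tame eigenfunctions centred at distance at least $\sqrt\ell$ from $Q^c$. For large $n$ each has at least half its mass in $Q$, so there are at most $2|Q|$ of them. Restrict them to $Q$ and orthonormalize. They become approximate eigenvectors of $H_Q$ with error $O(e^{-c\sqrt\ell})$.

A symmetric perturbation of $H_Q$ of norm $O(e^{-c'\sqrt\ell})$ makes all of them exact eigenvectors. By Weyl's inequality, their eigenvalues can be matched injectively with eigenvalues of $H_Q$ within that distance. By tameness, matched unfolded values differ by $O(n^{-p/4})=o(1/|\Lambda|)$.

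The expected number of unmatched eigenvalues of $H$ in $J$ centred in $Q$ is at most $(\varepsilon_R+o(1))|Q|$. By the definition and continuity of $N$, the expected number of unfolded eigenvalues of $H_Q$ within $C/|\Lambda|$ of $\mathcal U$ is $(|\mathcal U|+o(1))|Q|$. So the same bound holds for the unmatched ones among them.

Each unmatched eigenvalue contributes at most $w$ to the integral in (14), and each matched pair contributes $o(1/|\Lambda|)$. Letting $n\to\infty$ and then $R\to\infty$ proves (14).

**Step 2: no clusters.** We show that
$$\sum_{Q\in\mathcal Q}\int_{\mathcal U}\mathbb E(\mathcal M_Q(I_u)-1)_+\,du\to0.\tag{15}$$

List the eigenvalues centred at $0$ by branches. By (10) and part (2), we may refine so that $|N(\lambda)-N(\lambda_r)|\le Cr^{-p}$ on each branch. Put $G_r=\{\mathbb P(\Omega_0\mid\mathcal F_r)\ge1/2\}$. For every interval $B$, (13) gives
$$\mathbb P(G_r,N(\lambda_r)\in B)\le2\,\mathbb P(\Omega_0,N(\lambda_r)\in B)\le2|B|+Cr^{-p}.\tag{16}$$

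Given $\varepsilon>0$, retain finitely many branches. On each, retain only the configurations lying in $G_r$ for all $r\ge r_0$. With enough branches and large $r_0$, the mean number of discarded eigenvalues centred at $0$ is at most $\varepsilon$. Translate this selection to every site.

Let $\pi_y(w)$ be the expected number of pairs of distinct retained eigenvalues, centred at $0$ and $y$, whose unfolded values are within $w$.

For fixed $y$, we have $\pi_y(w)\to0$ as $w\to0$. Indeed, the number of pairs is bounded. Also, distinct eigenvalues have distinct unfolded values, because by (13) almost surely none lies in a closed nondegenerate interval on which $N$ is constant.

For $|y|\ge3r_0$, take $r=\lfloor|y|/3\rfloor$. The data $(G_r,\lambda_r)$ at $0$ and at $y$ are then independent, and (16) gives
$$\pi_y(w)\le C(w+|y|^{-p}).$$
Since $p>d$ and $n^{d/2}w\to0$, it follows that $\sum_{|y|\le\sqrt n}\pi_y(w)\to0$.

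Now $(\mathcal M_Q(I_u)-1)_+$ is at most the number of discarded eigenvalues counted by $\mathcal M_Q(I_u)$, plus the number of pairs of retained ones. So the left side of (15) is at most
$$(a_2-a_1)\Big(\varepsilon+\sum_{|y|\le\sqrt n}\pi_y(w)\Big).$$
This proves (15).

**Step 3: conclusion.** The count $\mathcal M_Q$ is additive in $Q$. Hence (13), (14) and (15) show that the first three terms of $\operatorname{err}(I_u)$ tend to zero in $L^1(\mathcal U)$. The cubes are congruent, so the fourth term equals $(\sum_Q\mathbb E\mathcal N_Q(I_u))^2/|\mathcal Q|$, which tends to zero in measure. Lemma 1(b) now proves Theorem C.

By a diagonal argument, there are Borel sets $\mathcal U_n\subset\mathcal U\cap[n^{-1/2},1-n^{-1/2}]$ with $|\mathcal U\setminus\mathcal U_n|\to0$ on which $\operatorname{err}(I_u(a_1,a_2))\to0$ uniformly, for each rational pair $a_1<a_2$. Put $J_n=J\cap N^{-1}(\mathcal U_n)$. Then $\nu(J\setminus J_n)\to0$.

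For any $E_n\in J_n$, Lemma 1(a) gives independent Poisson limits for $\xi_{n,E_n}$ on every finite rational partition of a bounded interval. Hence $\xi_{n,E_n}\Rightarrow\Pi$. ∎
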